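\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers
\theoremstyle{definition}
\newtheorem{Theorem}[subsubsection]{Theorem}
\newtheorem{Proposition}[subsubsection]{Proposition}
\newtheorem{Lemma}[subsubsection]{Lemma}
\newtheorem{Corollary}[subsubsection]{Corollary}
\newtheorem{Definition}[subsubsection]{Definition}
\newtheorem{Remark}[subsubsection]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Dd}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\dv}{\mathrm{div}}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Aug}{Aug}
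\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}

\title{Finite descent sets for varieties with abelian fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The complement of a hyperplane arrangement in general position in $\PP^n$, $n\ge2$, has abelian fundamental group, which puts it out of reach of Chabauty-Kim theory. Dan-Cohen has proposed to treat such varieties by means of the full motivic rational homotopy type. We show that the fundamental group is often enough, if it is used at all primes at once. Over the $S$-integers of an abelian number field, only finitely many adelic integral points survive abelian descent on the complement of five lines in general position, or of $2n+1$ general hyperplanes in $\PP^n$. The number $2n+1$ is sharp. This follows from a criterion for subvarieties of tori of any dimension, which establishes for them the finiteness predicted by the exponential local-global principle. The proof replaces the subspace theorem by two recent theorems of analytic number theory. We also show that motivic augmentations place no constraint at all on these complements.
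\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $Z$ be a nonempty open subscheme of $\Spec\mathcal O_K$ for a number field $K$, and let $X$ be a closed subscheme of the torus $T=\Gm^N$ over $Z$. The group $\Gamma=T(Z)$ is finitely generated. Reduction modulo a closed point $\qq\in Z$ extends to its profinite completion $\widehat\Gamma$, so the integral points $X(Z)$ lie in the \emph{descent set}
\[
\Des(X)=\{\gamma\in\widehat\Gamma \;:\; \gamma\bmod\qq\in X(\FF_\qq)\text{ for every closed point }\qq\in Z\}.
\]
An element of $\Des(X)$ is a solution, modulo every prime, of a system of exponential Diophantine equations whose exponents are allowed to be profinite integers. Every adelic integral point of $X$ that survives descent along the covers $T\xrightarrow{t}T$ gives such an element.

Suppose $X$ contains no translate of a nontrivial subtorus. Then $X(Z)$ is finite by the subspace theorem \cite{Lau}. The exponential local-global principle of Skolem \cite{Sko}, in the strong form suggested by \cite{HV,Sto}, predicts that $\Des(X)=X(Z)$, and in particular that $\Des(X)$ is finite. But elements of $\widehat\Gamma$ have no height. Neither the subspace theorem nor Vojta's inequality applies to them.

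The question is of special interest when $X$ is the complement of $m\ge n+1$ hyperplanes in general position in $\PP^n$, with $n\ge2$. Here $X$ and the ambient torus have the same fundamental group, so the covers above are cofinal among all finite \'etale covers. Chabauty-Kim theory \cite{Kim} works at a single prime and draws its strength from the nonabelian part of $\pi_1$. It therefore gives nothing for $X$. For this reason Dan-Cohen \cite{DC} proposes to replace $\pi_1$-torsors by augmentations of the motivic cochain algebra $C^*(X)$, with the complement of four lines as a test case. Our purpose is to show that an abelian fundamental group can nevertheless force finiteness.

For $g\in T(\overline K)$ put
\[
X_g=\{a\in X(\overline K): ag\in X(\overline K)\}.
\]
Call $X$ \emph{thin} if, for every nontrivial cocharacter $\lambda:\Gm\to T$, the set $X_{\lambda(s)}$ is finite for all but finitely many $s\in\overline K{}^\times$. This is the expected behavior when $2\dim X_K\le N$.

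\begin{Theorem}\label{main}
Let $K$ be abelian over $\QQ$ and let $X\subset T$ be thin. Then there is an integer $M\ge1$ such that $\Des(X)\to\Gamma/\Gamma^M$ is injective. In particular, $\Des(X)$ is finite.
\end{Theorem}

There is no condition on the rank of $\Gamma$ or on the dimension of $X$.

\begin{Theorem}\label{hyper}
Let $K$ be abelian over $\QQ$, let $n\ge2$, and let $X$ be the complement in $\PP^n_Z$ of $m$ hyperplanes which are in general position in every fiber. Assume either that $m\ge3n-1$, or that $m\ge2n+1$ and the arrangement satisfies the nonempty open condition of Definition \ref{general}. Then $\Des(X)$ is finite. Consequently, only finitely many conjugacy classes of sections of $\pi_1^{\text{\rm\'et}}(X_K)\to\Gal(\overline K/K)$ come from a local integral point at every closed point of $Z$.
\end{Theorem}

This covers any five lines in general position in the plane. For example, over any $\ZZ[1/S]$ with $2,3\in S$, there are only finitely many quadruples of \emph{profinite} units satisfying
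\[
1+a+b=c,\qquad 1+2a+3b=d
\]
modulo all primes outside $S$. With $m\le2n$ hyperplanes, even $X(Z)$ can be infinite (Remark \ref{sharp}). Our proof makes no use of the subspace theorem. So it also gives, in these cases, a proof by descent of the finiteness of $X(Z)$, which is due to Ru and Wong \cite{RW}.

Higher rational homotopy cannot do the same.

\begin{Proposition}\label{nogo}
Let $Z\subsetneq\Spec\ZZ$ be open, let $p\in Z$, and let $X$ be the complement in $\PP^n_Z$ of $m\ge n+1$ hyperplanes in general position in every fiber, with $n\ge2$. Then the map
\[
\Aug(X)(\QQ_p)\to\Aug_{F\phi}(X)(\QQ_p)
\]
from motivic to filtered $\phi$ augmentations is surjective. Hence every function on $X(\ZZ_p)$ obtained from the localization maps of \cite{DC} is identically zero.
\end{Proposition}

Here is the idea of Theorem \ref{main}. Let $\gamma,\gamma'\in\Des(X)$ be close, and put $\delta=\gamma'/\gamma$. If $q-1$ is composed almost entirely of primes $p$ for which $\delta$ is a $p$th power, then $\delta$ reduces modulo $q$ to a torsion point $\zeta$ of small order. Thus $\gamma$ reduces into $X_\zeta$. For thin $X$ this set is usually finite, so the profinite point $\gamma$ is congruent to one of a few algebraic points of bounded height. Such a point then has the same power residue symbols at $q$ as $\gamma$, which can happen only for few $q$. We run this argument on one dyadic interval of primes $p$ after another, and conclude that $\delta=1$.

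The supply of primes $q$ comes from the Type II estimate of OpenAI \cite{OA1}. The count of power residues comes from a zero-free strip for Dedekind zeta functions, due to OpenAI \cite{OA2} in the cases needed for Theorem \ref{hyper} and to Liu \cite{Liu} in general. These are preprints of 2026. We state what we use as Theorems \ref{strip} and \ref{typeII}.

We do not prove that $\Des(X)=X(Z)$. Nor does Theorem \ref{main} reach the four line complement; see Section \ref{four}.

Skolem's principle is known for two-term equations by Schinzel \cite{Sch} and in rank one by Bartolome, Bilu and Luca \cite{BBL}. For function fields see Poonen--Voloch \cite{PV} and Sun \cite{Sun}. For curves, \emph{nonabelian} descent gives finiteness at a single place, by Betts--Stix \cite{BS} and by Zehavi's proof of the Chabauty-Kim dimension inequality \cite{Zeh}. The surface treated by Dan-Cohen and Jarossay \cite{DCJ} also has nonabelian $\pi_1$. We know of no earlier result like Theorem \ref{hyper} for a variety with abelian fundamental group and units of arbitrary rank. Several of our tools have precedents. Primes with smooth group order drive Poonen's heuristic \cite{Poo}. Power residue arguments go back to Schinzel and to Corrales-Rodrig\'a\~nez and Schoof \cite{CS}, and reduction to torsion points is used by Zannier \cite{Zan}. Other families of primes are extracted from the same Type II estimate in \cite{OA1,OA2}. Proposition \ref{nogo} is an application of obstruction theory in the manner of Sullivan and Pridham \cite{Pri}.

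\subsection{Notation and Terminology}
We write $U=\mathcal O(Z)^\times$, so that $\Gamma=U^N$, and $U^\dv$ for the group of elements of $\overline K{}^\times$ having a positive power in $U$. The group of all roots of unity is $\mu_\infty$, and $K^\cyc=K(\mu_\infty)$. The absolute logarithmic height is $\mathrm h$. The letters $p,q,r,\ell$ denote primes. For a finite set $\Mm$ of positive integers we put $\sigma(\Mm)=\sum_{m\in\Mm}1/m$. Outside Section \ref{primes}, implied constants depend only on $Z$ and $X\subset T$ unless we say otherwise.

\section{A criterion for finiteness in an abstract setting}

\subsection{Profinite units}

\subsubsection{}
Theorem \ref{main} may be checked after a finite extension $K'/K$. Indeed, $\widehat\Gamma\to\widehat{\Gamma'}$ is injective and respects descent sets. So throughout this section we assume $K=\QQ(\mu_w)$ with $12\mid w$. Write $U=\mu_w\times\Lambda$ with $\Lambda$ free of rank $\rho$. Then
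\[
\widehat U=\mu_w\times\prod_\ell\Lambda\otimes\ZZ_\ell .
\]
We denote the component of $u\in\widehat U$ in $\Lambda\otimes\ZZ_\ell$ by $u_\ell$, and write it additively. For every $t\ge1$, an element of $\widehat U$ is congruent modulo $t$th powers to an element of $U$ of height $O(t)$.

\subsubsection{}\label{zetaq}
For each prime $q\equiv1\pmod w$ fix an embedding $\iota_q:\overline K\to\overline\QQ_q$. It determines a prime $\qq$ of $K$ with residue field $\FF_q$, which lies in $Z$ when $q$ is large. Given $\delta\in\widehat\Gamma$, let $\zeta_q(\delta)\in T(\overline K)$ be the torsion point of order dividing $q-1$ whose image under $\iota_q$ reduces to $\delta\bmod\qq$. If $q-1=ab$ and $\delta$ is an $a$th power, then $\zeta_q(\delta)^b=1$.

\subsection{Torsion translates}

\begin{Lemma}\label{lift}
The set of $g$ for which $X_g$ is infinite is constructible. Moreover, there is a constant $\Delta$ with the following properties. Let $\zeta$ be a torsion point of order $L$ with $X_\zeta$ finite.
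\begin{enumerate}
\item $X_\zeta$ has at most $\Delta$ points. Each has degree at most $\Delta$ over $K(\zeta)$ and coordinates of height at most $\Delta$.
\item For all but at most $\Delta L$ of the primes $q$ with $q-1$ divisible by $w$ and by $L$, the following holds. If $\bar a$ and $\bar a\cdot\overline{\iota_q(\zeta)}$ both lie in $X(\FF_\qq)$, then $\bar a$ is the reduction of $\iota_q(\alpha)$ for some $\alpha\in X_\zeta$ with $\iota_q(\alpha)\in T(\ZZ_q)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $Y=\{(a,g):a,ag\in X\}$, mapping to $T$ by $g$. By Noetherian induction, $T_K$ is a finite disjoint union of strata $V=V'\cap\{f\ne0\}$, with $V'$ closed and integral and $f$ a Laurent polynomial over $\mathcal O_K$, such that one of two things holds. Either all fibers of $Y$ over $V$ are infinite, or $(Y_V)_{\rm red}\to V$ is finite \'etale (possibly empty). This gives the first assertion, and $\zeta$ lies in a stratum of the second kind.

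The rank of the cover bounds the number and the degrees of the points of $X_\zeta$. Each coordinate function on the cover satisfies a monic equation over $\mathcal O(V)$. The coefficients are Laurent polynomials divided by powers of $f$, so their values at $\zeta$ have bounded height. This proves (1).

After removing finitely many primes from $Z$, the cover stays finite \'etale over the locus $f\ne0$ in the closure of $V'$. The nonzero algebraic integer $f(\zeta)$ has degree $O(L)$ and bounded conjugates, so its norm has $O(L)$ prime factors. For every other $q$, the point $\iota_q(\zeta)$ is a $\ZZ_q$-point of this locus. Hensel's lemma now gives (2).
\end{proof}

The next two lemmas are standard.

\begin{Lemma}\label{sah}
If $\theta\in K^\cyc\cap U^\dv$, then $\theta^w\in\mu_\infty U$.
\end{Lemma}

\begin{proof}
Identify $\Gal(K^\cyc/K)$ with the group of $\tau\in\widehat\ZZ^\times$ congruent to $1$ modulo $w$. Since $w$ is even, it contains an element $\tau_0=1+w\epsilon$ with $\epsilon\in\widehat\ZZ^\times$. Put $c(\tau)=\tau(\theta)/\theta\in\mu_\infty$. The Galois group is abelian, so $c(\tau)^{\tau_0-1}=c(\tau_0)^{\tau-1}$. Thus $c(\tau)^w=\tau(\omega)/\omega$ for $\omega=c(\tau_0)^{1/\epsilon}$. Hence $\theta^w/\omega\in K\cap U^\dv=U$.
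\end{proof}

\begin{Lemma}\label{index}
Let $F\supset K$ have degree $d$ over $\QQ$, and let $a\in F^\times\setminus U^\dv$ have height at most $\Delta$. If $a\in U\cdot(F^\times)^t$, then $t\ll d^{2\rho+2}$.
\end{Lemma}

\begin{proof}
Write $a=\omega\,\theta^t\prod_j u_j^{e_j}$, where $\omega\in\mu_w$ and $u_1,\dots,u_\rho$ is a basis of $\Lambda$. For an integer $R\ge1$, Dirichlet's theorem gives $1\le b\le R^\rho$ and integers $f_j$ with $|be_j/t-f_j|\le1/R$. Put $\theta'=\theta^b\prod_j u_j^{f_j}$. Up to a root of unity, $\theta'^{\,t}=a^b\prod_j u_j^{tf_j-be_j}$. Therefore
\[
\mathrm h(\theta')\le R^\rho\Delta/t+O(1/R).
\]
As $a\notin U^\dv$, the element $\theta'$ is not a root of unity, so $\mathrm h(\theta')\gg d^{-2}$ by Dobrowolski's theorem \cite{Dob}. Take $R$ to be a large multiple of $d^2$.
\end{proof}

\begin{Definition}
A torsion point $\zeta\in T(\overline K)$ is \emph{regular} if $X_\zeta$ is finite and each point of $X_\zeta$ has a coordinate outside $U^\dv$.
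\end{Definition}

\begin{Proposition}\label{irregular}
Suppose $X$ is thin. Then there are finitely many characters $\chi_i$ of $T$ and roots of unity $\omega_i\ne1$ such that every irregular torsion point $\zeta\ne1$ satisfies $\chi_i(\zeta)=\omega_i$ for some $i$.
\end{Proposition}

\begin{proof}
We use the Manin-Mumford theorem for tori: the Zariski closure of a set of torsion points is a finite union of torsion translates of subtori. For a proof independent of the subspace theorem, see \cite[\S4.2]{BG}. A thin $X$ contains no translate of a nontrivial subtorus. So $X(\overline K)$ meets each coset of $\mu_\infty^N$ in a finite set.

First consider the irregular $\zeta$ with $X_\zeta$ finite. Let $\alpha\in X_\zeta$ have all its coordinates in $U^\dv$, and let $a$ be one of them. Over $K^\cyc$ it has at most $\Delta$ conjugates, all in $\mu_\infty a$. Taking the norm shows that $a^{\Delta!}\in K^\cyc$, so $a^{w\Delta!}\in\mu_\infty U$ by Lemma \ref{sah}. Since $\mathrm h(a)\le\Delta$, Northcott's theorem confines $\alpha$ to finitely many cosets of $\mu_\infty^N$. Hence there are finitely many such $\alpha$. As $\alpha\zeta\in X(\overline K)$, there are finitely many such $\zeta$.

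Now let $C$ be a component of the Zariski closure of the set of all irregular torsion points. It is a torsion translate of a subtorus. Suppose $\dim C>0$. By the previous paragraph and constructibility, $X_g$ is infinite for all $g$ in a dense open subset of $C$. The one-parameter subgroups of a torus are jointly dense, so thinness shows that $C$ is not a subtorus. Thus every component other than $\{1\}$ has the form $\xi H$, with $H$ a subtorus and $\xi\notin H$ torsion. Choose a character $\chi_i$ which is trivial on $H$ but not on $\xi$, and put $\omega_i=\chi_i(\xi)$.
\end{proof}

\subsection{Power residues}

\begin{Theorem}[{\cite[Theorem 1.2]{OA2}, \cite[Theorem 17.1]{Liu}}]\label{strip}
There is an absolute constant $c\in(0,1/2)$ such that no Dedekind zeta function has a zero with real part greater than $1-c$.
\end{Theorem}

The first reference covers abelian extensions of cyclotomic fields containing $\mu_{12}$. This is enough when $X$ is linear, because a finite $X_\zeta$ then has at most one point, which is rational over $K(\zeta)$.

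\begin{Lemma}\label{split}
Let $F$ be a number field, $\beta\in F^\times$, and $E=F(\mu_t,\beta^{1/t})$. Suppose that $E$ is generated over $\QQ$ by at most $C$ elements of height at most $C$, and that $[E:\QQ]\le x^{c/3}$, where $x\ge4$. Then the number of primes $q\in(x,2x]$ with $q\equiv1\pmod t$, such that some embedding $F\to\QQ_q$ takes $\beta$ to a $t$th power, is $O_C(x/[E:F])$.
\end{Lemma}

\begin{proof}
All $[E:F]$ extensions of such an embedding to $E$ land in $\QQ_q$. They give distinct primes of $E$ of norm $q$. So it is enough to show that $E$ has $O_C(x)$ primes with norm in $(x,2x]$.

Put $n=[E:\QQ]$. Some linear combination of the generators, with integer coefficients of size at most $n^2$, is a primitive element. Its height is $O_C(\log 2n)$. Mahler's bound for the discriminant of its minimal polynomial \cite[\S1.6]{BG} gives $\log|d_E|\ll_C n^3$.

Fix a smooth function $\phi\ge0$ supported in $[1/2,3]$ with $\phi\ge1$ on $[1,2]$, and let $\tilde\phi$ be its Mellin transform. The explicit formula reads
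\[
\sum_{\mathfrak p,\ j\ge1}\phi(N\mathfrak p^j/x)\log N\mathfrak p=\tilde\phi(1)x-\sum_{\zeta_E(s)=0}\tilde\phi(s)x^s .
\]
The trivial zeros contribute $O(n)$. There are $O(\log|d_E|+n\log(|y|+2))$ nontrivial zeros with imaginary part in $[y,y+1]$, and $\tilde\phi$ decays rapidly in vertical strips. By Theorem \ref{strip} the right side is $O_C(x+n^3x^{1-c})=O_C(x)$.
\end{proof}

\subsubsection{}\label{constants}
We fix the integers
\[
s=2N+4\rho+9,\qquad k=\max\big(100,\lceil(6s+9)/c\rceil\big).
\]

\begin{Proposition}\label{rare}
Let $\gamma,\gamma'\in\Des(X)$ and $\delta=\gamma'/\gamma$. Let $P$ be large and $x\ge P^k$. Then there are $O(x/P)$ primes $q\in(x,2x]$ such that
\begin{itemize}
\item[(a)] $q-1$ is divisible by $w$ and by $s$ distinct primes in $(P,2P]$, and
\item[(b)] $\zeta_q(\delta)$ is regular, of order at most $P^2$.
\end{itemize}
Neither the implied constant nor the lower bound on $P$ depends on $\gamma,\gamma'$.
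\end{Proposition}

\begin{proof}
There are at most $P^{2N+2}$ torsion points $\zeta$ of order at most $P^2$. Discard the exceptional primes of Lemma \ref{lift}(2) for each regular one. This costs $O(P^{2N+4})=O(x/P)$ primes.

Let $q$ be a remaining prime and put $\zeta=\zeta_q(\delta)$. Let $t\mid q-1$ be a product of $s$ distinct primes in $(P,2P]$. Both $\gamma$ and $\gamma\delta$ reduce into $X(\FF_\qq)$. So $\gamma\bmod\qq$ is the reduction of $\iota_q(\alpha)\in T(\ZZ_q)$ for some $\alpha\in X_\zeta$. We count the primes $q$ belonging to a fixed triple $(\zeta,\alpha,t)$.

Put $F=K(\zeta,\alpha)$. Its degree is $d\ll P^2$. Choose a coordinate $\alpha_i\notin U^\dv$, and choose $u\in U$ of height $O(t)$ congruent to $\gamma_i$ modulo $t$th powers. Put $\beta=\alpha_i/u$. For each of our primes, $\iota_q$ maps $F$ into $\QQ_q$, and $\iota_q(\beta)$ is a unit which is a $t$th power modulo $q$. Hence it is a $t$th power in $\QQ_q$. The field $E=F(\mu_t,\beta^{1/t})$ is generated by $2N+3$ elements of bounded height. Its degree is at most $dt^2\le P^{2s+3}\le x^{c/3}$. So Lemma \ref{split} applies.

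It remains to bound $[E:F]$ from below. By Kummer theory $[E:F(\mu_t)]=t/t_0$, where $t_0$ is the product of the primes $p\mid t$ for which $\beta$ is a $p$th power in $F(\mu_t)$. The prime factors of $t$ are odd and lie in $(P,2P]$, so $\varphi(t)$ is prime to $t$. Taking norms, we see that $\beta$ is a $t_0$th power in $F$. Lemma \ref{index}, applied to $\alpha_i$, gives $t_0\ll d^{2\rho+2}$. Also $[F(\mu_t):F]\ge\varphi(t)/d$. Therefore
\[
[E:F]\gg t^2d^{-2\rho-3}\gg P^{2s-4\rho-6}.
\]
There are $O(P^{2N+2+s})$ triples. So the total number of primes is
\[
\ll xP^{2N+4\rho+8-s}=x/P.\qedhere
\]
\end{proof}

\begin{Lemma}\label{trivial}
Let $u\in\widehat U$ and $v\ge0$, and suppose $u_\ell$ is not divisible by $\ell^{v+1}$. Let $P$ be large, $x\ge P^k$, $j>v$ and $\ell^j\le4P$. Then there are $O(x\ell^{v-2j})$ primes $q\in(x,2x]$ such that $q-1$ is divisible by $w$ and by $\ell^j$, and $u\equiv1\pmod\qq$.
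\end{Lemma}

\begin{proof}
Put $t=\ell^j$, and choose $\beta\in U$ of height $O(t)$ congruent to $u$ modulo $t$th powers. For the primes in question, $\iota_q(\beta)$ is a $t$th power in $\QQ_q$. Put $E=K(\mu_t,\beta^{1/t})$ and write $[E:K(\mu_t)]=\ell^{j-e}$. By Kummer theory, $\beta$ is a root of unity times $\theta^{\ell^e}$ for some $\theta\in K(\mu_t)$. By Lemma \ref{sah}, the image of $\beta^w$ in $\Lambda$ is divisible by $\ell^e$. Hence $\ell^e\mid w\ell^v$, and $[E:K]\gg\ell^{2j-v}$. Now apply Lemma \ref{split}.
\end{proof}

\subsection{Primes with prescribed predecessors}\label{primes}

We need primes $q$ for which the factors of $q-1$ are drawn from sets about which we know nothing except their size. The notation of this subsection is local to it.

\begin{Proposition}\label{supply}
Fix integers $k\ge100$ and $A\ge1$, and a positive even integer $w'$. Let $P$ be sufficiently large in terms of these, and let $\Pp$ be a set of primes in $(P,2P]$. Suppose that either
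\begin{itemize}
\item[(a)] $Y=2P$ and $\Mm$ is a set of primes in $(2P,4P]$, or
\item[(b)] $\Mm=\{Y\}$, where $Y$ is a power of a prime dividing $w'$.
\end{itemize}
Assume that $\sigma(\Pp)$ and $\sigma(\Mm)$ are at least $(\log P)^{-A}$, and put $x=YP^{k+1/2}$. Then there are
\[
\gg_{k,A,w'}\ \frac{x\,\sigma(\Mm)\,\sigma(\Pp)^k}{(\log x)^2}
\]
primes $q\in(x,2x]$ of the form
\[
q=1+w'\,m\,n\,p_1\cdots p_k ,
\]
where $m\in\Mm$, the $p_i$ are distinct elements of $\Pp$, and $n\le P^{1/2}$ has all its prime factors greater than $\log P$.
\end{Proposition}

We first state the results we quote, and then give the proof in paragraphs \ref{sequence}--\ref{cheb3}.

\subsubsection{}
Let $\Rr(y)$ be the set of positive integers with no prime factor $\le y$. Put $V(y)=\prod_{p\le y}(1-1/p)$. By Mertens' theorem $V(y)\sim\kappa/\log y$, where $\kappa=0.56\ldots$. Put
\[
L=\log x,\qquad W=\exp(L^{0.24}).
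\]
Given $J\ge1$, fix $0.1<a_1<\dots<a_J<0.2$. Let $\mathcal G_i$ be the set of primes in $[\exp(L^{a_i}),\exp(2L^{a_i})]$, and call the primes in these sets \emph{marked}. Let $\nu_i(h)$ be the number of primes of $\mathcal G_i$ dividing $h$, and put
\[
\Ww(h)=\prod_{i=1}^J\frac{\nu_i(h)\,2^{1-\nu_i(h)}}{\sigma(\mathcal G_i)} .
\]
Since $\sigma(\mathcal G_i)\to\log2$, we have $0\le\Ww\ll_J1$.

\begin{Theorem}[{special case of \cite[Theorem 3.1]{OA1}}]\label{typeII}
Fix $\eta,D>0$, and let $J$ be sufficiently large in terms of them. Let $H_1,H_2\ge x^\eta$ with $H_1H_2\asymp x$. Let $F$ satisfy $|F|\le1$ and $F(ph)=F(h)$ for every marked prime $p$. Let $|\beta_n|\le1$ be supported on $\Rr(W)\cap[H_2,2H_2]$. Then for every interval $I\subset[H_1,2H_1]$,
\[
\sum_{l\in I}\sum_n\Big(\one_{l\text{ prime}}-\frac{\one_{l\in\Rr(W)}}{V(W)\log l}\Big)\beta_n\,F(ln-1)\,\Ww(ln-1)\ll xL^{-D},
\]
uniformly in $F$, $\beta$ and $I$.
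\end{Theorem}

\begin{Theorem}[{special case of Fouvry--Radziwi\l\l\ \cite[Corollary 1.1(i)]{FR}}]\label{typeI}
Fix $\epsilon,D>0$. Let $H=H_1H_2$ with $H^\epsilon\le H_2\le H^{0.009}$. Let $|\alpha_l|\le1$ be supported on $(H_1,2H_1]$, and let $r$ run over the primes in a subinterval of $(H_2,2H_2]$. Then
\[
\sum_{e\le H^{0.505}}\Big|\sum_{lr\equiv-1\ (e)}\alpha_l-\frac1{\varphi(e)}\sum_{(lr,e)=1}\alpha_l\Big|\ll H(\log H)^{-D}.
\]
\end{Theorem}

The condition in \cite{FR} for moduli of size $Q$ is $H_2\le Q^{-11/12}H^{17/36-\epsilon'}$ with $\epsilon'>0$. It holds here because $\frac{17}{36}-\frac{11}{12}\cdot0.505>0.0093$.

\subsubsection{The sequence}\label{sequence}
Let $\eta<0.003$ be a small positive absolute constant, to be chosen at the end. Put $B=A(k+1)+5$, and fix $J$ as in Theorem \ref{typeII} for $\eta$ and $D=3B+9$. Let $F$ be the indicator function of the integers
\[
h=w'\,m\,b\,r\,p_1\cdots p_k ,
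\]
where $m\in\Mm$, the $p_i\in\Pp$ are distinct, $r$ is a prime in $(P^{1/4},P^{1/2}]$, and $b$ is any product of marked primes. For large $P$ this factorization is unique up to the order of the $p_i$, and marked primes occur only in $b$. So $F$ satisfies the hypothesis of Theorem \ref{typeII}. Put
\[
a_d=F(d-1)\,\Ww(d-1)\,\one_{x<d\le2x},\qquad \Xx=\sum_da_d .
\]
A prime $q$ with $a_q\ne0$ has the required form, with $n=br\le2x/(w'YP^k)\le P^{1/2}$.

To bound $\Xx$ from below, keep only those $b$ which are the product of one prime from each $\mathcal G_i$. They satisfy $b=x^{o(1)}$ and $\sum_b\Ww(b)/b=1$. Given $m$, $b$ and the $p_i$, the condition $x<d\le2x$ confines $r$ to a subinterval of $(P^{1/4},P^{1/2}]$ containing $\gg x/(mbp_1\cdots p_kL)$ primes. Hence
\[
\tag{1}
\Xx\gg x\,\sigma(\Mm)\,\sigma(\Pp)^k/L\ge xL^{4-B}.
\]
As $a_d$ is bounded, it is enough to prove that $\sum_qa_q\log q\gg\Xx$.

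\subsubsection{Congruence sums}
Put $g(e)=1/\varphi(e)$ if $(e,w')=1$, and $g(e)=0$ otherwise. Put $R(e)=\sum_{e\mid d}a_d-g(e)\Xx$. We claim that
\[
\tag{2}
\sum_{e\le x^{0.504}}|R(e)|\ll xL^{-B}.
\]
If $(e,w')>1$ then $R(e)=0$. For the other $e$, write $d-1=lr$. Apart from the condition $x<d\le2x$, the weight $a_d$ is a bounded function of $l$ alone. Cut the ranges of $l$ and $r$ into intervals whose endpoints have ratio at most $1+L^{-B-3}$. This gives $O(L^{2B+8})$ boxes. Theorem \ref{typeI} applies to each box on which $x<d\le2x$ holds throughout, since $x^{1/(4k+8)}\le r\le x^{0.005}$. The boxes crossing the boundary involve only those $d$ which lie in two intervals of length $O(xL^{-B-3})$. They contribute $\ll\sum_d(\tau(d)+L)\ll xL^{-B}$, where $\tau$ is the divisor function.

This proves (2) with $\sum_{(d-1,e)=1}a_d$ in place of $\Xx$. If $a_d\neq0$, a common prime factor of $e$ and $d-1$ is at least $\exp(L^{0.1})$. So restoring $\Xx$ costs $O(xL\exp(-L^{0.1}))$ in total, and (2) follows.

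Let $\fS=\prod_p(1-g(p))(1-1/p)^{-1}$, which is positive because $w'$ is even. Put $z=x^\eta$. For $y\in\{W,z\}$ and $n\in\Rr(z)$ with $n\le2\sqrt x$, we have $g(n)=(1+o(1))/n$. The fundamental lemma of the sieve \cite[\S6.5]{FI} gives
\[
\tag{3}
\sum_{l\in\Rr(y)}a_{ln}=\frac{\fS\Xx V(y)}n\Big(1+O\big(\exp(-0.003L/\log y)\big)+o(1)\Big)+O\Big(\sum_e|R(en)|\Big).
\]
Here $e\le x^{0.003}$ runs over products of primes $\le y$, and the implied constants are absolute. The product $en\le x^{0.504}$ determines $e$ and $n$. So by (1) and (2), the remainders summed over $n$ are $O(\Xx L^{-4})$.

\subsubsection{Chebyshev's identity}
Expand $\log d$ as a sum over the prime powers dividing $d$. For $d\in\Rr(z)$, the proper prime powers contribute $O(xL/z)$ in all. Therefore
\[
\sum_qa_q\log q\ge\Sigma_0-\Sigma_1-\Sigma_2+o(\Xx),
\]
where
\begin{align*}
\Sigma_0&=\sum_{d\in\Rr(z)}a_d\log d,\\
\Sigma_1&=\sum_{z<p\le2\sqrt x}\log p\sum_{n\in\Rr(z)}a_{pn},\\
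\Sigma_2&=\sum_{\substack{n\in\Rr(z)\\1<n\le\sqrt x}}\ \sum_pa_{pn}\log p .
\end{align*}
Indeed, in a factorization $d=pn$ with $n>1$, either $n\le\sqrt x$ or $p\le2\sqrt x$.

Write $\varepsilon$ for any quantity of the form $O(\eta^{-1}\exp(-0.003/\eta))+o(1)$, with an absolute implied constant. We have $V(z)L\to\kappa/\eta$ and $\sum_{z<p\le2\sqrt x}(\log p)/p\sim(\frac12-\eta)L$. So (3) with $y=z$ gives
\[
\Sigma_0=\fS\Xx\Big(\frac\kappa\eta+\varepsilon\Big),\qquad
\Sigma_1=\fS\Xx\Big(\frac\kappa{2\eta}-\kappa+\varepsilon\Big).
\]

\subsubsection{}\label{cheb3}
In $\Sigma_2$ both variables exceed $x^\eta$, and $n\in\Rr(W)$. Cut their ranges into $O(L^{2B+8})$ boxes as before. On an interior box, Theorem \ref{typeII} and partial summation let us replace the weight $\one_{l\text{ prime}}\log l$ by $\one_{l\in\Rr(W)}/V(W)$, at a cost of $O(xL^{1-D})$. Both weights are $O(L)$, so the boundary boxes cost $O(xL^{-B})$ altogether. Using (3) with $y=W$, we obtain
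\[
\Sigma_2=\frac1{V(W)}\sum_{\substack{n\in\Rr(z)\\1<n\le\sqrt x}}\ \sum_{l\in\Rr(W)}a_{ln}+o(\Xx)
=\fS\Xx\Big(\sum_{\substack{n\in\Rr(z)\\1<n\le\sqrt x}}\frac1n+o(1)\Big).
\]

Let $\varpi$ be Buchstab's function, and put $u=1/(2\eta)$. By the asymptotic formula for integers without small prime factors \cite[Chapter III.6]{Ten}, the last sum tends to
\[
\int_1^u\varpi(v)\,dv=(u+1)\varpi(u+1)-1 .
\]
The equality follows from $(v\varpi(v))'=\varpi(v-1)$ and $2\varpi(2)=1$. Since $\varpi(v)=\kappa+O(\exp(-v))$, we find
\[
\Sigma_2=\fS\Xx\Big(\frac\kappa{2\eta}+\kappa-1+\varepsilon\Big).
\]
Thus $\Sigma_0-\Sigma_1-\Sigma_2=\fS\Xx(1+\varepsilon)$. For $\eta$ small and $P$ large this is at least $\fS\Xx/2$. Proposition \ref{supply} follows. \qed

\subsection{Proof of the criterion}

We now prove Theorem \ref{main}. Let $k$ be as in paragraph \ref{constants}, and let $\chi_i,\omega_i$ be as in Proposition \ref{irregular}. Note that $k\ge s$.

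\subsubsection{}
Let $P_0>w$ be a large constant depending only on $Z$ and $X\subset T$, such that $\log P_0$ exceeds the orders of all the $\omega_i$. Put
\[
M=w\prod_{p\le2P_0}p .
\]
Let $\gamma,\gamma'\in\Des(X)$, and suppose that $\delta=\gamma'/\gamma$ is an $M$th power. We must show that $\delta=1$. We abbreviate $\zeta_q=\zeta_q(\delta)$.

Let $\Pp(P)$ be the set of primes $p\in(P,2P]$ such that $\delta$ is a $p$th power. Call $P$ \emph{rich} if
\[
\sigma(\Pp(P))\ge\frac1{4\log P}.
\]
The reciprocals of all the primes in $(P,2P]$ sum to $(\log2+o(1))/\log P$. In particular, $P_0$ is rich.

\subsubsection{If $P\ge P_0$ is rich, then so is $2P$}\label{step1}
Suppose not. Let $\Mm$ be the set of primes $\ell\in(2P,4P]$ such that $\delta$ is not an $\ell$th power. Then $\sigma(\Mm)\ge1/(4\log P)$. Apply Proposition \ref{supply}(a) with $w'=w$, $A=2$ and $\Pp=\Pp(P)$. We obtain $\gg x/(\log P)^{k+3}$ primes
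\[
q=1+w\,\ell\,n\,p_1\cdots p_k\in(x,2x],\qquad\ell\in\Mm .
\]
For each of them $\delta$ is a $wp_1\cdots p_k$th power. So the order of $\zeta_q$ divides $\ell n\le P^2$. Every prime factor of $\ell n$ exceeds $\log P$, so $\chi_i(\zeta_q)\ne\omega_i$ for all $i$. By Proposition \ref{irregular}, either $\zeta_q$ is regular or $\zeta_q=1$.

By Proposition \ref{rare}, the first case occurs for $O(x/P)$ primes. For each $\ell\in\Mm$, some coordinate $u$ of $\delta$ has $u_\ell$ not divisible by $\ell$. So by Lemma \ref{trivial} with $v=0$ and $j=1$, the second case occurs for $\ll\sum_{\ell\in\Mm}x/\ell^2\ll x/P$ primes. None of these constants depends on $\gamma$ or $\gamma'$. We therefore have a contradiction if $P_0$ was chosen large enough.

\subsubsection{Conclusion}
By paragraph \ref{step1} there are arbitrarily large rich $P$. Suppose that $\delta\ne1$. From here on, constants may depend on $\delta$.

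Since $\delta$ is a $w$th power, its component in $\mu_w^N$ is trivial. So there are a prime $\ell$ and a coordinate $u_0$ of $\delta$ with $(u_0)_\ell\ne0$. Let $P$ be large and rich, and let $Y=\ell^j$ be the least power of $\ell$ exceeding $(\log P)^{k+3}$. Apply Proposition \ref{supply}(b) with $w'=w\ell$, $A=k+4$ and $\Pp=\Pp(P)$. We obtain
\[
\tag{*}
\gg\frac x{Y(\log P)^{k+2}}
\]
primes $q=1+w\ell^{j+1}np_1\cdots p_k$ in $(x,2x]$. For each of them the order of $\zeta_q$ divides $\ell^{j+1}n\le P^2$. By Proposition \ref{irregular} there are three cases.
\begin{itemize}
\item $\zeta_q$ is regular. This occurs for $O(x/P)$ primes, by Proposition \ref{rare}.
\item $\zeta_q=1$. Then $u_0\equiv1\pmod\qq$. This occurs for $O(x/Y^2)$ primes, by Lemma \ref{trivial}.
\item $\chi_i(\zeta_q)=\omega_i$ for some $i$. The prime factors of $n$ exceed $\log P$, so the order $e>1$ of $\omega_i$ is a power of $\ell$. If $\chi_i(\delta)_\ell$ were zero, then $\chi_i(\delta)$ would be an $\ell^a$th power for every $a$, and its reduction would have order prime to $\ell$. So $u=\chi_i(\delta)^e$ has $u_\ell\ne0$, while $u\equiv1\pmod\qq$. By Lemma \ref{trivial} this also occurs for $O(x/Y^2)$ primes.
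\end{itemize}
The total is $O(x/Y^2)$. As $Y>(\log P)^{k+3}$, this contradicts (*) for large $P$. Hence $\delta=1$, and Theorem \ref{main} is proved. \qed

\section{Finiteness in Examples}

\subsection{Hyperplane complements}

\subsubsection{}\label{arr}
Let $f_1,\dots,f_m$ be linear forms in $n+1$ variables over $\mathcal O(Z)$, any $n+1$ of which form a basis. The map $(f_1:\dots:f_m)$ embeds the complement $X\subset\PP^n_Z$ of the corresponding hyperplanes as a closed subscheme of $T=\Gm^m/\Gm\simeq\Gm^{m-1}$.

Let $V\subset K^m$ be the image of $(f_1,\dots,f_m)$. It has dimension $n+1$, and any $n+1$ coordinates of a vector in $V$ determine the others linearly. For $I\subset\{1,\dots,m\}$, let $V_I\subset V$ be the subspace on which the coordinates in $I$ vanish. Its dimension is $\max(0,n+1-|I|)$.

\begin{Definition}\label{general}
Let $m\ge2n+1$. The arrangement is \emph{general} if
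\[
\dim V_A\cap(V_B+V_C)\le1
\]
for every partition $\{1,\dots,m\}=A\sqcup B\sqcup C$ with $|A|,|C|\le n-1$ and $|B|\le n$.
\end{Definition}

If $m\ge3n-1$ there is no such partition, so every arrangement in general position is general. For all $m\ge2n+1$ the condition is open and nonempty. Indeed, $|B|+|C|\ge n+2$, so $V_B\cap V_C=0$, and $V_B+V_C$ has dimension $2n+2-|B|-|C|$. For a generic choice of the forms indexed by $A$, its intersection with $V_A$ has dimension $\max(0,2n+2-m)\le1$.

\begin{Proposition}\label{thin}
The complement of a general arrangement of $m\ge2n+1$ hyperplanes in $\PP^n$ is thin.
\end{Proposition}

\begin{proof}
Let $\lambda(s)=(s^{a_1},\dots,s^{a_m})$, where $a_1\le\dots\le a_m$ are not all equal. Put
\[
W=\{v\in V\otimes K(s):\lambda(s)v\in V\otimes K(s)\}.
\]
For all but finitely many $s_0$, the set $X_{\lambda(s_0)}$ is the intersection of $T(\overline K)$ with the projective space of the specialization of $W$ at $s_0$. So we may assume that $\dim W\ge2$, and it is enough to show that some coordinate vanishes identically on $W$.

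Normalize so that $a_{m-n}=0$. Let $A$, $B$, $C$ be the sets of $i$ with $a_i<0$, $a_i=0$, $a_i>0$. Let $v\in W$ have no pole at $s=0$, and put $v'=\lambda(s)v$. The last $n+1$ coordinates of $v'$ have no pole at $0$, so none of its coordinates do. Evaluating at $0$, we find
\[
v(0)\in V_A,\qquad v'(0)\in V_C,\qquad v(0)-v'(0)\in V_B .
\]
The vectors $v(0)$ form a space of dimension $\dim W$. Hence
\[
\tag{*}
\dim V_A\cap(V_B+V_C)\ge2 .
\]

In particular $|A|\le n-1$, that is, $a_n\ge a_{m-n}$. The same argument for $\lambda^{-1}$ gives $a_{m-n+1}\le a_{n+1}$. Since $n+1\le m-n$, we get $a_{m-n+1}\le0$, and so $|C|\le n-1$. As the arrangement is general, (*) forces $|B|\ge n+1$. Then $V_B=0$, so $\lambda(s)v=v$ for every $v\in W$. Thus the coordinates outside $B$ vanish on $W$, and there is at least one such coordinate.
\end{proof}

Together with Theorem \ref{main}, this proves the first assertion of Theorem \ref{hyper}.

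\begin{Remark}\label{sharp}
Suppose $n+1\le m\le2n$. Split the indices into two sets $A,C$ of size at most $n$. Choose $v\in V_A$ with no zero coordinate in $C$, and $v'\in V_C$ with no zero coordinate in $A$. After shrinking $Z$, the points $v+uv'$ with $u\in U$ form an infinite subset of $X(Z)$. So $2n+1$ cannot be lowered in Theorem \ref{hyper}.
\end{Remark}

\subsection{The four line complement}\label{four}

For $n=2$ and $m=4$, Remark \ref{sharp} rules out finiteness, but one expects the descent set to be degenerate. Our argument does not show this. If $\zeta$ has distinct coordinates, then $X_\zeta$ is an open subset of a line, and $\gamma\bmod\qq$ is no longer tied to an algebraic point.

On the other hand, $X_\zeta$ is empty when exactly three of the four coordinates of $\zeta$ agree. To exploit this in paragraph \ref{step1}, one would need Proposition \ref{supply} with prescribed $\ell$th power residue symbols. That is a condition whose density is a negative power of $x$, whereas Theorem \ref{typeII} saves only powers of $\log x$.

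\section{Comparison with Chabauty-Kim theory}

In this section $X\subset T$ is as in paragraph \ref{arr}, with $n\ge2$ and $m\ge n+1$. By Hattori \cite{Hat}, $X(\mathbb C)$ has the homotopy type of the $n$-skeleton of the standard $(m-1)$-torus. So $X\to T$ induces an isomorphism on fundamental groups, and identifies $H^*(X(\mathbb C))$ with $H^*(T(\mathbb C))$ truncated above degree $n$.

\subsection{From descent sets to Galois sections}

The following completes the proof of Theorem \ref{hyper}.

\begin{Corollary}
Under the hypotheses of Theorem \ref{hyper}, only finitely many conjugacy classes of sections of $\pi_1^{\text{\rm\'et}}(X_K)\to\Gal(\overline K/K)$ come from $X(\mathcal O_\qq)$ at every closed point $\qq\in Z$. Each of them determines the corresponding point of $\prod_\qq X(\mathcal O_\qq)$ uniquely.
\end{Corollary}

\begin{proof}
By Kummer theory, the conjugacy classes of sections form the set $\varprojlim_t T(K)/T(K)^t$, and likewise over each $K_\qq$. The coordinates of a section as in the statement have valuation $0\in\widehat\ZZ$ at every $\qq\in Z$. The group $K^\times/U$ has finite index in the free abelian group on the closed points of $Z$. It follows that the section lies in $\widehat\Gamma$.

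The map $T(\mathcal O_\qq)\to\varprojlim_t T(K_\qq)/T(K_\qq)^t$ is injective. So the local point at $\qq$ is the image of the section under $\widehat\Gamma\to T(\mathcal O_\qq)$. In particular the section lies in the finite set $\Des(X)$.
\end{proof}

\subsection{Augmentations}

\subsubsection{}
We use the language of \cite{DC}. Let $\Dd$ be the derived $\infty$-category of Ind-objects of a neutral Tannakian category of characteristic $0$ in which $\Ext^i$ vanishes for $i\ge2$. The same vanishing then holds for Ind-objects, and every object of $\Dd$ is the sum of its shifted cohomology objects. The examples we need are mixed Tate motives over $Z$ \cite{DG} and admissible filtered $\phi$ modules over $\QQ_p$ \cite{Ban}.

A commutative algebra $C$ in $\Dd$ is \emph{connected} if the cofiber of $\one\to C$ lies in $\Dd^{\ge1}$. For an algebra $R$ over the field of coefficients, $\Aug(C)(R)$ is the set of homotopy classes of algebra maps $C\to R\otimes\one$.

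\begin{Lemma}\label{onetype}
Let $C_0\to C$ be a map of connected commutative algebras whose fiber $V_0$ lies in $\Dd^{\ge3}$. Then $\Aug(C)(R)\to\Aug(C_0)(R)$ is bijective.
\end{Lemma}

\begin{proof}
Form the Hirsch extension $C_1=C_0\otimes_{\Sym V_0}\one$, which maps to $C$. It has an exhaustive filtration with graded pieces $C_0\otimes\Sym^j(V_0[1])$ for $j\ge0$, so it is connected. The cofiber of $V_0\to C_0$ is $C$. It maps to $C_1$, and gives a section of $C_1\to C$ in $\Dd$. The cofiber of this section is filtered by $(C_0/\one)\otimes V_0[1]$ and the graded pieces with $j\ge2$. These all lie in $\Dd^{\ge3}$. So the fiber $V_1$ of $C_1\to C$ lies in $\Dd^{\ge3}$. Moreover $V_0\to V_1$ is null, because $V_1\to C_1$ is split injective and $V_0\to C_1$ is null.

Iterating, we obtain algebras $C_i$ with colimit $C$, and fiber sequences of mapping spaces
\[
\Hom(C_{i+1},R\otimes\one)\to\Hom(C_i,R\otimes\one)\to\Hom_\Dd(V_i,R\otimes\one).
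\]
For $j\le1$ we have
\[
\pi_j\Hom_\Dd(V_i,R\otimes\one)=\prod_{a\ge3}\Ext^{a-j}(H^aV_i,R\otimes\one)=0 .
\]
So each transition map is bijective on $\pi_0$ and surjective on $\pi_1$. The lemma follows from the Milnor sequence.
\end{proof}

\subsubsection{Proof of Proposition \ref{nogo}}
The algebra $C^*(X)$ is mixed Tate, by the Gysin sequence. By Hattori's theorem, the fiber of $C^*(T)\to C^*(X)$ lies in degrees $\ge n+1\ge3$. The same holds in the filtered $\phi$ realization. By Lemma \ref{onetype} we may therefore replace $X$ by $T$ on both sides.

Now $C^*(T)$ is the free commutative algebra on $\QQ(-1)[-1]^{\oplus(m-1)}$. So the map in question is
\[
\log_p:\ T(Z)\otimes\QQ_p\to\QQ_p^{m-1}.
\]
There is a prime $\ell\notin Z$, and $\log_p\ell\ne0$. Hence this map is surjective.

Thus the filtered $\phi$ augmentation attached to any point $x\in X(\ZZ_p)$ comes from a motivic augmentation of the whole algebra $C^*(X)$. Restrict the latter to any stage of the Iwanari tower used in \cite{DC}. We see that a function on the local augmentation space at that stage which vanishes on the image of the global one must vanish at $x$. \qed

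\end{document}
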